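\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Universal finite-size corrections for gradient interfaces]
{Universal finite-size corrections for uniformly convex gradient interface models}
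\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Capillary-wave theory and conformal field theory predict that the partition function of a rough interface, once its extensive part is removed, behaves like that of a continuum free field. We prove this prediction for the Ginzburg--Landau $\nabla\phi$ model with a smooth uniformly convex potential, with no smallness condition on the anharmonicity. On tori of any shape and any dimension $d\ge2$, the correction is given by a zeta-regularized determinant, up to an algebraically smaller error. In planar rectilinear polygons, we obtain the Cardy--Peschel corner logarithm together with the constant term. In particular, the planar model has central charge one in the sense of finite-size scaling. The correction is much smaller than the fluctuations of the field. To reach it, we follow the principle behind Duerinckx's weak correctors and estimate ensemble averages through Malliavin derivatives and duality.

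\bigskip\noindent
{\sc MSC-class:} 82B24, 60K35, 35B27, 60H07, 58J52.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$ and let $V\in C^3(\R)$ be an even potential such that, for some $\lambda\in(0,1]$,
\begin{equation}\label{eq:V}
\lambda\le V''\le\lambda^{-1},\qquad |V'''|\le\lambda^{-1}.
\end{equation}
Given a sublattice $\Lambda\subset\Z^d$ of finite index $N$, we denote by $L$ the length of its shortest nonzero vector. The $\nabla\phi$ interface model with tilt $p\in\R^d$ on the torus $\Z^d/\Lambda$ has Hamiltonian and partition function
\[H(\phi):=\sum_{x\in\Z^d/\Lambda}\,\sum_{i=1}^dV\big(p_i+\phi(x+e_i)-\phi(x)\big),\qquad
Z_\Lambda:=\int_{\{\phi(0)=0\}}e^{-H(\phi)}\prod_{x\ne0}d\phi(x).\]
Our aim is to determine $Z_\Lambda$, and its analogue with Dirichlet boundary conditions, up to a factor $1+o(1)$.

We first recall what is known on large scales. By the work of Funaki and Spohn~\cite{FS}, see also~\cite{Sh}, the free energy per site $-\frac1N\log Z_\Lambda$ converges along large cubes to the surface tension $\sigma(p)$, and Dirichlet conditions give the same limit. Naddaf and Spencer~\cite{NS} and Giacomin, Olla, and Spohn~\cite{GOS} showed that the fluctuations of $\phi$ converge to a Gaussian free field with covariance $(-\nabla\cdot\bar\Aa\nabla)^{-1}$, and Miller~\cite{Mi} treated planar domains. The stiffness $\bar\Aa$ is defined by a homogenization problem, and Armstrong and Wu~\cite{AW} proved that $\bar\Aa=D^2\sigma(p)$. Algebraic convergence rates for the finite-volume surface tension and its derivatives are obtained in~\cite{Da,AW,AD}. These rates leave an error in $\log Z$ that grows with the size of the system.

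The physics literature makes a much finer prediction: the part of $\log Z$ that is not a sum of local contributions should be that of the limiting free field. This is the Casimir term of capillary-wave theory~\cite{GF,CFG} and the L\"uscher term of effective string theory~\cite{Lu}. In two dimensions, it is the case $c=1$ of the formulas of Bl\"ote, Cardy, and Nightingale~\cite{BCN}, Affleck~\cite{Af}, and Cardy and Peschel~\cite{CP}, which express finite-size corrections in terms of the central charge. To state it, set
\begin{equation}\label{eq:Zbar}
\bar Z_\Lambda:=\Big(\frac{N}{2\pi\det_\zeta(-\nabla\cdot\bar\Aa\nabla)}\Big)^{1/2},
\end{equation}
where $\det_\zeta$ is the zeta-regularized product of the nonzero eigenvalues on $\R^d/\Lambda$. For the present model, the prediction reads as follows.

\begin{conj}[Finite-size universality]\label{conj}
As $L\uparrow\infty$ with $N/L^d$ bounded,
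\[Z_\Lambda=e^{-N\sigma(p)}\,\bar Z_\Lambda\,(1+o(1)).\]
In a large planar polygon with zero boundary values, the partition function is likewise asymptotic to $\det_\zeta(-\triangle)^{-1/2}$, up to local bulk, boundary, and corner factors.
\end{conj}

For quadratic $V$, this is a statement on determinants of discrete Laplacians, which is well understood~\cite{DD88,Ke,CJK,IK}. Beyond exactly solvable models, the closest result that we know is due to Giuliani and Mastropietro~\cite{GM}, who identified the central charge in the free energy of weakly perturbed Ising models by renormalization group methods. We are not aware of a previous result of this precision for anharmonic interfaces away from a perturbative regime. The conjecture does not follow from the central limit theorem. That theorem describes finitely many long-wavelength modes, whereas all $N$ modes contribute to $\log Z_\Lambda$, and a change of order $L^{-d}$ in the local statistics would already affect the answer.

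We prove Conjecture~\ref{conj} for all tori and all rectilinear lattice polygons, with algebraic error bounds. Adding a mass term $\frac m2\sum\phi^2$ to $H$ and integrating in $m$ reduces the problem to comparing $\E[\phi(0)^2]$ in two geometries with precision $o(L^{2-d})$. If the two fields are coupled, their gradients differ by about $L^{-d/2}$ at best, which is too large in high dimensions. The same threshold occurs in stochastic homogenization, where Duerinckx~\cite{Du} showed how to pass it for ensemble averages. His idea is to give up pathwise estimates on the random object, to follow instead the spatial decay of its Malliavin derivative, and to move solution operators onto the test variable by duality. We apply this idea to the Langevin dynamics of the interface, viewed as a functional of its noise. There are two ingredients.
\begin{enumerate}[(i)]
\item \emph{Homogenization of the first derivative:}\\
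The Malliavin derivative of $\phi$ is a heat kernel in a random environment. In Section~\ref{sec:hom} we show that it is algebraically close to a Gaussian kernel as soon as the Langevin equation holds locally. Related estimates in equilibrium appear in~\cite{CF,AW}, but we also need non-reversible ensembles. The proof uses the coupling of~\cite{FS} and Gaussian concentration, in the spirit of~\cite{AD}.
\smallskip\item \emph{Weak comparison of two tori:}\\
The field on a torus is the field on a covering torus driven by a periodic noise. In Section~\ref{sec:tori} we interpolate between periodic and independent noises, as Clozeau, Josien, Otto, and Xu~\cite{CJOX} did to study the bias of representative volume elements. The variation of an ensemble average then only involves Malliavin derivatives at two points at distance at least $L$. The product of first derivatives produces the determinant. The second derivative is treated by duality, and Nash's H\"older estimate is enough to show that it is of lower order.
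\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item Constants $c,C>0$, including those implicit in $\lesssim,\gtrsim,\simeq,\gg$, depend only on $d,\lambda$. Subscripts indicate other dependences. The exponents $\alpha,\beta,\delta\in(0,\frac12]$ depend only on $d,\lambda$ and may be decreased finitely many times.
\item A quantity is \emph{negligible} if it decays faster than any power of the large parameter at hand.
\item On the lattice, $\nabla_iu(x):=u(x+e_i)-u(x)$ and $\nabla\cdot g(x):=\sum_i(g_i(x)-g_i(x-e_i))$. Derivatives of $V$ act componentwise on vectors.
\item $\|\cdot\|_q$ is the $\ell^q$ norm, $B_r(x)$ is a lattice ball, $B_r:=B_r(0)$, and $\br t:=1+t$.
\item $\bar P_t(x):=(4\pi t)^{-d/2}(\det\bar\Aa)^{-1/2}\exp(-\frac1{4t}x\cdot\bar\Aa^{-1}x)$. By Poisson summation, lattice and continuum convolutions of these kernels agree up to negligible relative errors when all times are large. We use this without further mention.
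\end{enumerate}

\section{Main results}
Throughout, $\bar\Aa=\bar\Aa(p)$ is the matrix constructed in Proposition~\ref{prop:hom}. It coincides with the usual stiffness $D^2\sigma(p)$, see Remark~\ref{rem:id}.

\subsection{Tori}
The first result is uniform with respect to the shape of the torus.

\begin{theor}[Casimir term]\label{th:tori}
Let $d\ge2$. There is $\beta>0$ such that, for all $p\in\R^d$ and all finite-index sublattices $\Lambda\subset\Z^d$ with $L\gg1$,
\[\Big|\frac1N\log Z_\Lambda+\sigma(p)-\frac1N\log\bar Z_\Lambda\Big|\,\lesssim\,L^{-d-\beta}.\]
In particular, if $N/L^d$ is bounded, then $Z_\Lambda=e^{-N\sigma(p)}\bar Z_\Lambda(1+O(L^{-\beta}))$.
\end{theor}

\subsection{Polygons}
Let now $d=2$ and $p=0$. By a \emph{polygon} we mean the interior $\Omega$ of a finite union of closed unit squares of the grid $\Z^2$, such that no vertex is adjacent to exactly two squares of $\Omega$ that are diagonally opposite. Holes are allowed. Let $N_+$ and $N_-$ be the numbers of corners of angle $\frac\pi2$ and $\frac{3\pi}2$. For an integer $n\ge1$, set $D:=n\Omega\cap\Z^2$ and
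\[Z(n\Omega):=\int_{\R^D}\exp\Big(-\sum_{e}V(\nabla\phi(e))\Big)\,d\phi,\]
where $\phi=0$ outside $D$ and the sum runs over edges with an endpoint in $D$. We denote by $\triangle_\Omega$ the continuum Dirichlet Laplacian.

\begin{theor}[Cardy--Peschel expansion]\label{th:poly}
There are $\beta>0$ and constants $\sigma_\partial,c_+,c_-$, depending only on $V$, such that for every polygon $\Omega$,
\begin{multline*}
\log Z(n\Omega)=-\sigma(0)|\Omega|n^2-\sigma_\partial|\partial\Omega|n+\Big(\frac{N_+}{16}-\frac{5N_-}{144}\Big)\log n\\
-\tfrac12\log{\det}_\zeta(-\triangle_\Omega)+c_+N_++c_-N_-+O_\Omega(n^{-\beta}).
\end{multline*}
\end{theor}

\begin{rems}
We spell out some special cases and the scope of the results.
\begin{enumerate}[(a)]
\item \emph{Modular invariance:}\\
For $d=2$, let $\tau$ be the modulus of the lattice $\bar\Aa^{-1/2}\Lambda$ and let $\eta$ be Dedekind's function. Kronecker's limit formula gives
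\[\bar Z_\Lambda=(\det\bar\Aa)^{1/4}\,(2\pi\operatorname{Im}\tau)^{-1/2}\,|\eta(\tau)|^{-2}.\]
\item \emph{Central charge:}\\
Take $d=2$ and $p=0$, so that $\bar\Aa$ is scalar, and $\Lambda=L\Z\times M\Z$. Since Theorem~\ref{th:tori} is uniform in $M$, we may let $M\uparrow\infty$ first. Any limit point of the free energy per site then equals
\[\sigma(0)-\frac{\pi}{6L^2}+O(L^{-2-\beta}),\]
which is the formula of~\cite{BCN,Af} with $c=1$.
\item \emph{L\"uscher term:}\\
For an $a\times b$ rectangle, $\det_\zeta(-\triangle)=(2a)^{-1/2}\eta(ib/a)$. The universal part of $\log Z$ is thus $\frac14\log a-\frac12\log\eta(ib/a)$, and its second term behaves like $\frac{\pi b}{24a}$ for large aspect ratios.
\item \emph{Limitations:}\\
The exponent $\beta$ is not expected to be optimal, and uniform convexity is essential to the method. Boundaries are only treated in the plane and at zero tilt. In that case a pathwise coupling is precise enough to replace ingredient~(ii).
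\end{enumerate}
\end{rems}

\section{Preliminary: heat kernels and Langevin dynamics}

\subsection{Heat kernel estimates}
A \emph{coefficient field} is a measurable family of diagonal matrices $\Aa(t,x)$, $x\in\Z^d$, with entries in $[\lambda,\lambda^{-1}]$. We denote by $P(t,x;s,y)$ the fundamental solution of $\partial_t-\nabla\cdot\Aa\nabla$. It is the transition probability from $(s,y)$ to $(t,x)$ of the random walk with jump rates $\Aa$. It is doubly stochastic, and exchanging $x$ and $y$ amounts to reversing time in $\Aa$, so all estimates have a backward version. We use the following classical bounds, see~\cite[Appendix~B]{GOS} and~\cite{DD}.

\begin{lem}[Nash--Aronson estimates]\label{lem:NA}
Set $g_t(x):=\br t^{-d/2}\exp(-c|x|\br t^{-1/2})$. For any coefficient field:
\begin{enumerate}[(i)]
\item $P(t,x;0,y)\lesssim g_t(x-y)$, and $P(t,x;0,y)\gtrsim t^{-d/2}$ if $t\ge1$ and $|x-y|\le t^{1/2}$;
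\item if $|x-x'|,|y-y'|\le\rho\le\br t^{1/2}$, then
\[|P(t,x;0,y)-P(t,x';0,y')|\lesssim(\rho\br t^{-1/2})^\alpha g_t(x-y).\]
\end{enumerate}
\end{lem}

By~(i) and the strong Markov property, the walk $X$ satisfies
\begin{equation}\label{eq:exit}
\mathbb P\Big[\sup_{s\le t}|X_s-X_0|\ge R\Big]\lesssim e^{-cR\br t^{-1/2}}.
\end{equation}
This is negligible for $R\gtrsim R_t:=t^{1/2}\log^2t$. On tori we need a decay rate that does not depend on the shape.

\begin{lem}[Decay on tori]\label{lem:torus}
Assume that $\Lambda$ has no nonzero vector shorter than $L\ge1$, and set
\[\vartheta(t):=\br t^{-d/2}\quad\text{for $t\le L^2$},\qquad\vartheta(t):=L^{1-d}t^{-1/2}\quad\text{for $t>L^2$}.\]
If $\partial_tu=\nabla\cdot\Aa\nabla u$ on $\Z^d/\Lambda$, and if $t\le L^2$ or $\sum u=0$, then $\|u(t)\|_2^2\lesssim\vartheta(t)\|u(0)\|_1^2$. Moreover, if $\bar\Aa\simeq\Id$, then $|\sum_{\gamma\in\Lambda}\bar P_t(\gamma)-\frac1N|\lesssim\vartheta(t)$ for $t\ge L^2$.
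\end{lem}

\begin{proof}
For $t\le L^2$, it suffices to periodize Lemma~\ref{lem:NA}(i). Let $\Lambda^*:=\{\xi:\xi\cdot\Lambda\subset2\pi\Z\}$. As $\Lambda$ is $L$-separated, Poisson summation gives $\sum_{\xi\in\Lambda^*}e^{-cL^2|\xi|^2}\lesssim NL^{-d}$. We claim that
\begin{equation}\label{eq:count}
\#\{\xi\in\Lambda^*:0<|\xi|\le r\}\lesssim NL^{1-d}r,\qquad0<r\le L^{-1}.
\end{equation}
If this set is not empty, some $\xi_0\in\Lambda^*$ satisfies $2r<|\xi_0|\le3r$. The translates of the set by $j\xi_0$, $0\le j\le(rL)^{-1}$, are then disjoint and lie in $\{|\xi|\le4/L\}$, which proves~\eqref{eq:count}. The bound on $\bar P_t$ follows by Poisson summation.

Let now $\sum u=0$ and $\|u(0)\|_1=1$, and set $e(t):=\|u(t)\|_2^2$. Splitting frequencies at $r$ gives $e\lesssim L^{1-d}r+r^{-2}\|\nabla u\|_2^2$. For $t\ge L^2$ we have $e\lesssim L^{-d}$, so we may choose $r=cL^{d-1}e$. We get $-e'\gtrsim L^{2d-2}e^3$, and we conclude by integration.
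\end{proof}

We also recall the algebraic form of Caccioppoli's inequality: for a cut-off $\chi$,
\begin{equation}\label{eq:cacc}
\sum\nabla(\chi^2w)\cdot\Aa\nabla w\,\ge\,c\sum\chi^2|\nabla w|^2-C\|\nabla\chi\|_\infty^2\sum_{\operatorname{supp}\chi+B_1}w^2.
\end{equation}

\subsection{Langevin dynamics}
On a finite torus, or on a finite domain with zero boundary values, consider for $m\ge0$
\begin{equation}\label{eq:lang}
d\phi_t=\big(\nabla\cdot V'(p+\nabla\phi_t)-m\phi_t\big)\,dt+\sqrt2\,db_t,
\end{equation}
where $b=(b(x))_x$ is a Brownian motion. We call the noise \emph{standard} if the $b(x)$ are independent standard Brownian motions. At sites where their noises agree, the difference $w$ of two solutions satisfies
\begin{equation}\label{eq:diff}
\partial_tw=\nabla\cdot\tilde\Aa\nabla w-mw
\end{equation}
for some coefficient field $\tilde\Aa$. For $m>0$ the flow is thus a strict contraction, and there is a unique stationary solution, which is a function of the past noise. For standard noise, it is reversible and its law is proportional to $\exp(-H-\frac m2\|\phi\|_2^2)$.

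Linearizing~\eqref{eq:lang}, we find
\begin{equation}\label{eq:resp}
\frac{\partial\phi_t(x)}{\partial\phi_s(y)}=e^{-m(t-s)}P(t,x;s,y),\qquad\Aa:=\operatorname{diag}V''(p+\nabla\phi),
\end{equation}
with $P$ periodized or killed at the boundary according to the geometry. Up to a factor $\sqrt2$, this is the Malliavin derivative of $\phi_t(x)$ with respect to $db_s(y)$. We shall use the Gaussian Poincar\'e inequality, which bounds the variance of a functional of a standard noise by the expected squared $L^2$ norm of its Malliavin derivative.

\section{Homogenization of the Malliavin derivative}\label{sec:hom}

The following local notion covers all the ensembles that we need.

\begin{defin}
Let $t\gg1$ and $K\ge1$. A random coefficient field $\Aa$ is \emph{$(t,K)$-admissible at $(s_0,x_0)$} if, on $[s_0,s_0+t]\times B_{2R_t}(x_0)$, we have
\[\Aa=\operatorname{diag}V''(p+\nabla\phi),\qquad d\phi_s=\big(\nabla\cdot V'(p+\nabla\phi_s)+f_s\big)\,ds+\sqrt2\,db_s,\]
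where the noise is standard on this set and where, for all $s,x,y$ in this range,
\[\E|\phi_s(x)-\phi_s(y)|^2+t^2\,\E|f_s(x)|^2\le K.\]
\end{defin}

\begin{prop}[Quantitative local limit theorem]\label{prop:hom}
There are $\beta>0$ and a symmetric matrix $\bar\Aa\simeq\Id$, depending only on $V,p$, such that any field that is $(t,K)$-admissible at $(0,0)$ satisfies
\[\sup_x\,\E|P(t,x;0,0)-\bar P_t(x)|\,\lesssim\,K^{1/2}t^{-d/2-\beta}.\]
\end{prop}

Tails beyond $R_t$ being negligible, a pointwise bound of this type implies a bound $K^{1/2}t^{-\beta}$ on the expected $\ell^1$ norm, up to decreasing $\beta$. Such bounds can be chained. Indeed, for any deterministic probability $\pi$ on $\Z^d$, a telescoping sum and the contractivity of $P$ on $\ell^1$ give
\begin{equation}\label{eq:chain}
\E\|P(nh,\cdot;0,0)-\pi^{*n}\|_1\le\sum_{j=0}^{n-1}\sum_y\pi^{*j}(y)\,\E\big\|P((j+1)h,\cdot;jh,y)-\pi(\cdot-y)\big\|_1.
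\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
The proof has four steps.

\step1 Lipschitz dependence on the coefficients.\\
Let $\rho:=t^{(1-\epsilon)/2}$ with $\epsilon:=\frac\alpha{3d+2}$. Choose a probability $\omega$ on $B_\rho$ with $\omega\lesssim\rho^{-d}$ and $|\nabla\omega|\lesssim\rho^{-d-1}$. For fixed $x$, set
\[Y(\Aa):=\sum_{x',y}\omega(x'-x)P(t,x';0,y)\,\omega(y).\]
Lemma~\ref{lem:NA}(ii) gives $|Y(\Aa)-P(t,x;0,0)|\lesssim t^{-d/2-\epsilon\alpha/2}$. We claim that for any two coefficient fields,
\begin{equation}\label{eq:lip}
|Y(\Aa)-Y(\Aa')|\lesssim t^{-3d/4-\alpha/4}\|\Aa-\Aa'\|_{L^2([0,t]\times\Z^d)}.
\end{equation}
Let $u$ be the backward solution for $\Aa$ with terminal datum $\omega(\cdot-x)$, and let $v$ be the forward solution for $\Aa'$ with initial datum $\omega$. Then
\[Y(\Aa)-Y(\Aa')=-\int_0^t\sum\nabla u\cdot(\Aa-\Aa')\nabla v.\]
The energy estimate gives $\int_0^t\|\nabla u\|_2^2\lesssim\rho^{-d}$. Denoting by $P'$ the kernel of $\Aa'$, we have $\nabla v(s,z)=\sum_y\nabla_zP'(s,z;0,y)(\omega(y)-\omega(z))$, so $|\nabla v|\lesssim t^{(1-\alpha)/2}\rho^{-d-1}$ by Lemma~\ref{lem:NA}(ii). With our choice of $\epsilon$, this proves~\eqref{eq:lip}.

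\step2 Comparison with a deterministic kernel.\\
Let $\phi^\circ$ solve~\eqref{eq:lang} on the cubic torus of side $3\lceil t\rceil$, with $m=0$, standard noise, and $\phi^\circ_0=0$. Set $\Aa^\circ:=\operatorname{diag}V''(p+\nabla\phi^\circ)$ on $B_t$ and $\Aa^\circ:=\Id$ elsewhere. Let $P^\circ$ be its kernel, and define $\Pi_t:=\E[P^\circ(t,\cdot;0,0)]$. We show that any $(t,K)$-admissible field satisfies
\begin{equation}\label{eq:Pi}
\sup_x\,\E|P(t,x;0,0)-\Pi_t(x)|\lesssim K^{1/2}t^{-d/2-\delta}.
\end{equation}
By translation invariance, $\phi^\circ$ is centered. Poincar\'e's inequality, \eqref{eq:resp}, and Lemma~\ref{lem:torus} then give
\begin{equation}\label{eq:var0}
\E|\phi^\circ_s(x)|^2\lesssim\log t,\qquad 0\le s\le t.
\end{equation}
If the noise is shifted by $\int_0^\cdot\xi$, the energy estimate shows that $\nabla\phi^\circ$ changes by at most $Ct^{1/2}\|\xi\|_{L^2}$ in space-time $L^2$ norm. As $V''$ is Lipschitz and $d\ge2$, \eqref{eq:lip} and Poincar\'e's inequality yield
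\[\Var[Y(\Aa^\circ)]\lesssim t^{1-3d/2-\alpha/2}\le t^{-d-\alpha/2}.\]

Next, drive $\phi^\circ$ by the noise of $\phi$ on $B_{2R_t}$ and by an independent noise elsewhere. On this ball, $w:=\phi-\phi^\circ$ solves $\partial_sw=\nabla\cdot\tilde\Aa\nabla w+f$. Let $\chi$ be a cut-off between $B_{R_t}$ and $B_{3R_t/2}$, and let $\bar w(s)$ be the mean of $w(s)$ for the weight $\chi^2$. We test the equation with $\chi^2(w-\bar w)$, noting that the time derivative of $\bar w$ does not contribute. Using~\eqref{eq:cacc}, \eqref{eq:var0}, and admissibility, we obtain
\[\E\int_0^t\sum_{B_{R_t}}|\Aa-\Aa^\circ|^2\lesssim\E\int_0^t\sum\chi^2|\nabla w|^2\lesssim R_t^d\,(K+\log t).\]
By~\eqref{eq:exit}, replacing a coefficient field by $\Id$ outside $B_{R_t}$ has a negligible effect on $Y$. Hence~\eqref{eq:lip} gives $\E|Y(\Aa)-Y(\Aa^\circ)|\lesssim K^{1/2}t^{-d/2-\alpha/5}$, and~\eqref{eq:Pi} follows.

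\step3 Construction of $\bar\Aa$.\\
Let $h\ge t^{1/2}$ and $nh\le t$. By~\eqref{eq:var0}, the field $\Aa^\circ$ is $(h,C\log t)$-admissible at $(jh,y)$ for all $j<n$ and $|y|\le\frac t2$. The mass of $\Pi_h^{*j}$ outside $B_{t/2}$ is negligible. Thus~\eqref{eq:Pi} and~\eqref{eq:chain} give, up to decreasing $\delta$,
\begin{equation}\label{eq:semi}
\E\|P^\circ(nh,\cdot;0,0)-\Pi_h^{*n}\|_1\lesssim nh^{-\delta}.
\end{equation}
In particular, $\|\Pi_{2h}-\Pi_h*\Pi_h\|_1\lesssim h^{-\delta}$. Let $\mu_h$ and $\Sigma_h$ be the mean and covariance of $\Pi_h$. The bound $\Pi_h\lesssim g_h$ implies $|\mu_h|\lesssim h^{1/2}$ and $\Sigma_h\simeq h\Id$. After decreasing $\delta$ again, it also gives
\[|\mu_{2h}-2\mu_h|\lesssim h^{1/2-\delta},\qquad|\Sigma_{2h}-2\Sigma_h|\lesssim h^{1-\delta}.\]
We sum these estimates over dyadic times and use $\mu_h/h\to0$. This produces a matrix $\bar\Aa\simeq\Id$ such that, for all dyadic $h\gg1$,
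\begin{equation}\label{eq:mom}
|\mu_h|\lesssim h^{1/2-\delta},\qquad|\Sigma_h-2h\bar\Aa|\lesssim h^{1-\delta}.
\end{equation}

\step4 Conclusion.\\
Given $t$, choose a dyadic $h$ such that $n:=\lfloor t/h\rfloor\simeq t^{\delta/4}$. Let $r:=t^{1/2-\nu}$ with $\nu>0$ small, and let $G\in C^3(\R^d)$ satisfy $|D^jG|\lesssim r^{-j}$ for $0\le j\le3$. We use~\eqref{eq:semi}, and we replace the $n$ factors $\Pi_h$ one at a time by Gaussians of covariance $2h\bar\Aa$, using Taylor's formula and~\eqref{eq:mom}. The remaining time $t-nh\le h$ costs $O(h^{1/2}/r)$. Therefore
\[\Big|\sum G\,\Pi_t-\int G\bar P_t\Big|\lesssim nh^{-\delta}+\frac{h^{1/2}}r+n\Big(\frac{h^{1/2-\delta}}r+\frac{h^{1-\delta}}{r^2}+\frac{h^{3/2}}{r^3}\Big)\lesssim t^{3\nu-\delta/8}.\]
Take for $G$ a bump function of width $r$ centered at $x$. As $\Pi_t$ inherits the H\"older bound of Lemma~\ref{lem:NA}(ii), we get
\[t^{d/2}|\Pi_t(x)-\bar P_t(x)|\lesssim t^{-\nu\alpha}+t^{(d+3)\nu-\delta/8}.\]
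Choosing $\nu$ small and combining this with~\eqref{eq:Pi} ends the proof.
\end{proof}

\begin{rem}[Identification of the stiffness]\label{rem:id}
For $p=0$, we may apply the proposition to the dynamics on a large cubic torus, whose law is invariant under lattice symmetries. This shows that $\bar\Aa$ is scalar. For any $p$, the stationary infinite-volume dynamics of~\cite{FS} is $(t,C\log t)$-admissible by the Brascamp--Lieb inequality. Hence $\bar\Aa$ is the homogenized matrix of~\cite{NS,GOS}, which equals $D^2\sigma(p)$ by~\cite{AW}. This last identification is not used in the proofs.
\end{rem}

\section{Weak comparison of tori}\label{sec:tori}

We now prove Theorem~\ref{th:tori}. For $m>0$, let $v_\Lambda(m):=\E[\phi(0)^2]$ under the probability on $\R^{\Z^d/\Lambda}$ proportional to $\exp(-H-\frac m2\|\phi\|_2^2)$. This variance depends on the details of $V$. The next result shows that its dependence on $\Lambda$ is nevertheless given by the method of images for the homogenized operator.

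\begin{prop}[Weak comparison]\label{prop:weak}
Let $\Lambda'\subset\Lambda$ have index $k$, and assume that $\Lambda$ has no nonzero vector shorter than $L\gg1$. Then
\[\int_0^\infty\Big|v_\Lambda(m)-v_{\Lambda'}(m)-\int_0^\infty e^{-mt}\sum_{\gamma\in\Lambda\setminus\Lambda'}\bar P_t(\gamma)\,dt\Big|\,dm\,\lesssim_k\,L^{-d-\beta}.\]
\end{prop}

\begin{proof}
Constants may depend on $k$. Set $\T':=\Z^d/\Lambda'$ and $N':=kN$. For $y,y'\in\T'$, write $y\sim y'$ if $y\ne y'$ and $y-y'\in\Lambda/\Lambda'$. Sums over $y\sim y'$ run over ordered pairs.

\step1 Interpolation formula.\\
Let $b'$ be a standard noise on $\T'$, and let $b$ be the lift to $\T'$ of an independent standard noise on $\Z^d/\Lambda$. For $\theta\in[0,1]$, let $\phi$ be the stationary solution of~\eqref{eq:lang} on $\T'$ with noise $\sqrt{1-\theta}\,b'+\sqrt\theta\,b$, and let $\pi_\theta$ be the law of $\phi_0$. This process is stationary in space and time, and its generator is
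\[\mathcal L_\theta=\mathcal L_0+\theta\mathcal M,\qquad\mathcal M:=\sum_{y\sim y'}\partial_y\partial_{y'},\qquad\partial_y:=\frac\partial{\partial\phi(y)}.\]
For $\theta=1$, it is the lift of the stationary solution on $\Z^d/\Lambda$. Setting $F(\phi):=\frac1{N'}\|\phi\|_2^2$, we thus have $\pi_1(F)=v_\Lambda(m)$ and $\pi_0(F)=v_{\Lambda'}(m)$.

As $m>0$ and $V'',V'''$ are bounded, the first two derivatives of the flow with respect to the initial datum decay exponentially. Hence $U_\theta:=\int_0^\infty(e^{t\mathcal L_\theta}F-\pi_\theta(F))\,dt$ is $C^2$, has derivatives of at most linear growth, and solves $-\mathcal L_\theta U_\theta=F-\pi_\theta(F)$. Since $\pi_{\theta'}(\mathcal L_{\theta'}U_\theta)=0$, we find
\[\pi_{\theta'}(F)-\pi_\theta(F)=(\theta'-\theta)\,\pi_{\theta'}(\mathcal MU_\theta).\]
By contractivity, the stationary solution is continuous in $\theta$ in mean square. It follows that $\frac d{d\theta}\pi_\theta(F)=\pi_\theta(\mathcal MU_\theta)$.

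Let $Q$ be the $\Lambda'$-periodization of the kernel $P$ in~\eqref{eq:resp}. Differentiating the flow twice with respect to $\phi_0$ gives
\begin{multline*}
\partial_y\partial_{y'}\phi_t(x)=-\int_0^te^{-m(t+s)}\sum_{z,i}\nabla_{z,i}Q(t,x;s,z)\,V'''(p_i+\nabla_i\phi_s(z))\\
\times\nabla_{z,i}Q(s,z;0,y)\,\nabla_{z,i}Q(s,z;0,y')\,ds.
\end{multline*}
We conclude that
\begin{equation}\label{eq:price}
v_\Lambda(m)-v_{\Lambda'}(m)=\int_0^1\Big(2\int_0^\infty e^{-2mt}q(t)\,dt+\mathcal E\Big)\,d\theta,
\end{equation}
where the following quantities depend on $m$ and $\theta$,
\begin{align*}
q(t)&:=\E\sum_{y\sim y'}Q(t,0;0,y)\,Q(t,0;0,y'),\\
\mathcal E&:=\frac2{N'}\int_0^\infty\E\sum_x\sum_{y\sim y'}\phi_t(x)\,\partial_y\partial_{y'}\phi_t(x)\,dt.
\end{align*}
All estimates below are uniform in $\theta$.

\step2 A priori bounds.\\
Let $\psi$ be $\phi$ minus its spatial mean. It is centered by translation invariance. The covariance matrix of the noise has norm at most $k$, so Poincar\'e's inequality and Lemma~\ref{lem:torus} give
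\begin{equation}\label{eq:psi}
\E|\psi_t(x)|^2\lesssim\int_0^\infty e^{-2ms}\vartheta(s)\,ds\lesssim\log L+L^{1-d}m^{-1/2}.
\end{equation}
The spatial mean of $\phi$ is a centered Ornstein--Uhlenbeck process with variance $\lesssim(mN')^{-1}\lesssim m^{-1}L^{-d}$.

\step3 First derivatives: with $\bar q(t):=\sum_{\gamma\in\Lambda\setminus\Lambda'}\bar P_{2t}(\gamma)$,
\begin{equation}\label{eq:first}
\int_0^\infty\!\!\int_0^\infty e^{-2mt}|q(t)-\bar q(t)|\,dt\,dm\lesssim L^{-d-\beta}.
\end{equation}
Unfolding the periodization, we have
\begin{equation}\label{eq:unfold}
q(t)=\E\sum_{y\in\Z^d}\sum_{\gamma\in\Lambda\setminus\Lambda'}P(t,0;0,y)\,P(t,0;0,y+\gamma).
\end{equation}
For $t\le L^2$, Lemma~\ref{lem:NA}(i) gives $q(t)\lesssim\br t^{-d/2}e^{-cL\br t^{-1/2}}$. We also have $q(t)\le1-Q(t,0;0,0)^2\lesssim t$. For $t\ge L^2$, Lemma~\ref{lem:torus} shows that both $q(t)$ and $\bar q(t)$ equal $\frac{k-1}{N'}+O(\vartheta(t))$. Altogether, for all $t,m>0$,
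\[|q(t)-\bar q(t)|\lesssim L^{-d}\min\big\{(t/L^2)^{1/2},(L^2/t)^{1/2}\big\}.\]
Let $\kappa>0$ be small. By this bound, the region where $t/L^2$ or $mL^2$ lies outside $[L^{-\kappa},L^\kappa]$ contributes $O(L^{-d-\kappa/2})$ to~\eqref{eq:first}.

In the remaining region, set $n:=\lceil L^{2\kappa}\rceil$ and $h:=t/n$. Then $4R_h<L$, so the noise is standard on every ball of radius $2R_h$. By Step~2, the field $\Aa$ is $(h,CL^{3\kappa})$-admissible at every point, with $f=-m\phi$. Proposition~\ref{prop:hom}, \eqref{eq:chain}, and spatial stationarity give
\[\E\|P(t,0;0,\cdot)-\bar P_t\|_1\lesssim L^{C\kappa-2\beta}.\]
Since $\sum_{\gamma\in\Lambda}g_t(y+\gamma)\lesssim L^{C\kappa-d}$, we deduce from~\eqref{eq:unfold} that $|q(t)-\bar q(t)|\lesssim L^{C\kappa-d-2\beta}$. Choosing $\kappa$ small and then decreasing $\beta$, we obtain~\eqref{eq:first}.

\step4 Second derivative:
\begin{equation}\label{eq:second}
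\int_0^\infty|\mathcal E|\,dm\lesssim L^{-d-\alpha}(\log L)^{1/2}.
\end{equation}
We move the outer solution operator onto the test variable $\phi_t$. Set
\[u_t(s,z):=\sum_x\psi_t(x)\,Q(t,x;s,z),\qquad W(s,z):=\sum_{y\sim y'}|\nabla_zQ(s,z;0,y)||\nabla_zQ(s,z;0,y')|,\]
and write $\|G\|_*^2:=\frac1{N'}\E\|G\|_2^2$. As $\sum_x\nabla_zQ(t,x;s,z)=0$, we may replace $\phi_t$ by $\psi_t$ in $\mathcal E$. Thus
\[|\mathcal E|\lesssim\int_0^\infty\!\!\int_0^te^{-m(t-s)}\|\nabla u_t(s)\|_*\,e^{-2ms}\|W(s)\|_*\,ds\,dt.\]
By stationarity in time, $\|\nabla u_t(s)\|_*$ only depends on $t-s$. The backward energy estimate gives $\int_{-\infty}^t\|\nabla u_t(s)\|_*^2\,ds\lesssim\|\psi_t\|_*^2$. Using the Cauchy--Schwarz inequality, \eqref{eq:psi}, and $d\ge2$, we get
\begin{equation}\label{eq:E}
|\mathcal E|\lesssim\big(m^{-1/2}(\log L)^{1/2}+m^{-3/4}L^{-1/2}\big)\int_0^\infty e^{-2ms}\|W(s)\|_*\,ds.
\end{equation}

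We estimate $W$ in $\ell^1$ and in $\ell^\infty$. Note that $W(s,z)\le k\sum_y|\nabla_zQ(s,z;0,y)|^2$. The forward energy estimate and Lemma~\ref{lem:torus} then give
\begin{equation}\label{eq:W1}
\int_T^\infty\frac1{N'}\|W(s)\|_1\,ds\lesssim\max_y\big\|Q(T,\cdot;0,y)-\tfrac1{N'}\big\|_2^2\lesssim\vartheta(T).
\end{equation}
Next, we claim that
\begin{equation}\label{eq:Winf}
\|W(s)\|_\infty\lesssim\br s^{-\alpha}\vartheta(s)\,e^{-cL\br s^{-1/2}}.
\end{equation}
For $s\le L^2$, this follows from Lemma~\ref{lem:NA}(ii) after unfolding as in~\eqref{eq:unfold}. For $s\ge L^2$, observe that $\nabla_zQ(s,z;0,\cdot)$ is the backward evolution of $\nabla_zQ(s,z;\frac s2,\cdot)$. The latter has zero sum, and its $\ell^1$ norm is $\lesssim s^{-\alpha/2}$ by Lemma~\ref{lem:NA}(ii). Lemma~\ref{lem:torus} then proves the claim.

For $T\ge1$, we combine~\eqref{eq:W1} and~\eqref{eq:Winf} with $\|W\|_2^2\le\|W\|_1\|W\|_\infty$ to find
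\[\int_T^{2T}\|W(s)\|_*\,ds\lesssim T^{(1-\alpha)/2}\vartheta(T)\,e^{-cLT^{-1/2}}\lesssim L^{1-d-\alpha}\min\{T/L^2,1\}.\]
For $T\le1$, the last bound follows from~\eqref{eq:Winf} alone. Inserting this into~\eqref{eq:E} and integrating in $m$, we obtain
\[\int_0^\infty|\mathcal E|\,dm\lesssim L^{1-d-\alpha}\sum_{T\in2^\Z}\big(T^{-1/2}(\log L)^{1/2}+T^{-1/4}L^{-1/2}\big)\min\{T/L^2,1\}.\]
The sum is $\lesssim L^{-1}(\log L)^{1/2}$, which is~\eqref{eq:second}. The proposition follows from~\eqref{eq:price}, \eqref{eq:first}, and~\eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tori}]
Let $Z_\Lambda(m):=\int\exp(-H-\frac m2\|\phi\|_2^2)\,d\phi$, the integral being over $\R^{\Z^d/\Lambda}$, and set
\[c_\Lambda(m):=\frac12\int_0^\infty e^{-mt}\sum_{\gamma\in\Lambda\setminus\{0\}}\bar P_t(\gamma)\,\frac{dt}t,\qquad r_\Lambda(m):=\frac1N\log Z_\Lambda(m)-c_\Lambda(m).\]
As $m\uparrow\infty$, we have $r_\Lambda(m)=\frac12\log\frac{2\pi}m-\sum_iV(p_i)+o(1)$, so that $r_\Lambda-r_{\Lambda'}\to0$. Since $\frac d{dm}\log Z_\Lambda(m)=-\frac N2v_\Lambda(m)$, Proposition~\ref{prop:weak} gives
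\begin{equation}\label{eq:r}
\sup_{m>0}|r_\Lambda(m)-r_{\Lambda'}(m)|\lesssim_kL^{-d-\beta}.
\end{equation}

We now let $m\downarrow0$ at fixed $\Lambda$. Integrating out the constant mode, we find $Z_\Lambda(m)\sim(\frac{2\pi}{mN})^{1/2}Z_\Lambda$. The zeta function of $m-\nabla\cdot\bar\Aa\nabla$ on $\R^d/\Lambda$ is the continuation of
\[\zeta_m(z)=\frac N{\Gamma(z)}\int_0^\infty t^{z-1}e^{-mt}\sum_{\gamma\in\Lambda}\bar P_t(\gamma)\,dt.\]
The terms $\gamma\ne0$ contribute $2Nc_\Lambda(m)$ to $\zeta_m'(0)$. The term $\gamma=0$ is a constant multiple of $m^{d/2-z}\Gamma(z-\frac d2)/\Gamma(z)$ and contributes $o(1)$. On the other hand, separating the lowest eigenvalue gives $\zeta'_m(0)=-\log m-\log\det_\zeta(-\nabla\cdot\bar\Aa\nabla)+o(1)$. In view of~\eqref{eq:Zbar}, this shows that
\[r_\Lambda(m)\,\longrightarrow\,r_\Lambda:=\frac1N\log(Z_\Lambda/\bar Z_\Lambda).\]
By~\eqref{eq:r} with $k=2^d$, the sequence $r_{2^j\Lambda}$ converges as $j\uparrow\infty$, and its limit differs from $r_\Lambda$ by $O(L^{-d-\beta})$. Applying~\eqref{eq:r} to $2^j\Lambda\subset2^j\Z^d$, whose index $N$ does not depend on $j$, we see that this limit equals $\lim_jr_{2^j\Z^d}$. As $\log\bar Z_{2^j\Z^d}=O(j)$ by scaling, the latter is $-\sigma(p)$.
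\end{proof}

\section{Finite-size corrections in polygons}

In this section we prove Theorem~\ref{th:poly}. We take $d=2$ and $p=0$, so that $\bar\Aa=\bar a\Id$, and constants may depend on the polygons involved. For $m>0$, let $\phi$ be the stationary solution of~\eqref{eq:lang} in $D=n\Omega\cap\Z^2$ with standard noise, extended by zero. It is centered as $V$ is even. Let $P^D$ be the kernel killed outside $D$, and let $\bar P^{n\Omega}_t$ be the kernel of $e^{t\bar a\triangle_{n\Omega}}$.

For a reversible diffusion with generator $\mathcal L$, we have $\Var[F]=\int_0^\infty\sum_y\E[\partial_yF\,\partial_ye^{t\mathcal L}F]\,dt$. Together with~\eqref{eq:resp}, this gives the Helffer--Sj\"ostrand formula
\begin{equation}\label{eq:HS}
\E[\phi(x)^2]=\int_0^\infty e^{-mt}\,\E[P^D(t,x;0,x)]\,dt.
\end{equation}
As $P^D(t,x;0,x)\lesssim\min\{\br t^{-1},e^{-ct/n^2}\}$, we get $\E[\phi(x)^2]\lesssim\log n$ uniformly in $m$.

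\subsection{Homogenization up to the boundary}

\begin{lem}\label{lem:dir}
There is $\delta>0$ such that, for all small enough $\kappa>0$, all $0<m\le n^{\kappa-2}$, and all $n^{1/3}\le t\le n^{2+\kappa}$,
\[\Big|\sum_{x\in D}\E[P^D(t,x;0,x)]-\Tr e^{t\bar a\triangle_{n\Omega}}\Big|\lesssim n^{2-\delta}t^{-1}.\]
\end{lem}

\begin{proof}
We first bound survival probabilities, and then iterate Proposition~\ref{prop:hom}.

\step1 A walk started within distance $R\ge1$ of $\partial(n\Omega)$ satisfies
\begin{equation}\label{eq:surv}
\mathbb P[\text{it stays in $D$ for a time $s$}]\lesssim\big(R/\min\{s^{1/2},n\}\big)^\alpha.
\end{equation}
Let $x_*$ be a nearest boundary site. For $R\le r\le n$, the ball $B_r(x_*)$ contains $\gtrsim r^2$ sites outside $D$. By the lower bound in Lemma~\ref{lem:NA}(i), a walk started in this ball is outside $D$ at time $4r^2$ with probability at least some $c_0>0$. By~\eqref{eq:exit}, it leaves $B_{Cr}(x_*)$ before that time with probability at most $c_0/2$ if $C$ is large. Iterating along a geometric sequence of radii proves~\eqref{eq:surv}. The same argument applies to the reversed walk and to Brownian motion.

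\step2 Pointwise estimate.\\
Choose integers $J_1\simeq n^{\alpha\beta/100}$ and $J_2\simeq n^{\beta/10}$, assume $\kappa\le\alpha\beta/200$, and set $t_0:=t/J_1$ and $h:=t_0/J_2$. Then $n^{1/4}\le h\le t_0\le n^2$ for large $n$. At both time scales $t_0$ and $h$, the field $\Aa$ is admissible with $K\lesssim n^{2\kappa}\log n$ wherever the corresponding ball lies in $D$. Fix $y\in D$ and set
\[u(s,x):=P^D(s,x;0,y),\qquad\bar u(s,x):=\bar P^{n\Omega}_s(x,y).\]
If $y$ is within $4R_{t_0}$ of the boundary, then~\eqref{eq:surv} on $[0,\frac t2]$ and Lemma~\ref{lem:NA}(i) on $[\frac t2,t]$ give $u(t,x)+\bar u(t,x)\lesssim n^{-\delta}t^{-1}$.

Otherwise, set $e_j:=\sup_x\E|(u-\bar u)(t_0+jh,x)|$. Killing is negligible up to time $t_0$, so Proposition~\ref{prop:hom} gives $e_0\lesssim K^{1/2}t_0^{-1-\beta}$. For $s\ge\frac{t_0}2$ we have $u,\bar u\lesssim t_0^{-1}$. If $x$ is within $4R_h$ of the boundary and $s\ge t_0$, then~\eqref{eq:surv} for the reversed walk improves this to $t_0^{-1}(R_h/t_0^{1/2})^\alpha$.

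For the other sites $x$, killing is negligible during a time $h$. Hence, for $s\ge t_0$,
\begin{align*}
u(s+h,x)&=\sum_{z\in B_{R_h}(x)}P(s+h,x;s,z)\,u(s,z)+O(t_0^{-1}h^{-1/2}),\\
\bar u(s+h,x)&=\sum_{z\in B_{R_h}(x)}\bar P_h(x-z)\,\bar u(s,z)+O(t_0^{-1}h^{-1/2}),
\end{align*}
where the second line also uses a Riemann sum and interior gradient bounds. Applying Proposition~\ref{prop:hom} at each $(s,z)$, we obtain
\[e_{j+1}\le\max\big\{Ct_0^{-1}(R_h/t_0^{1/2})^\alpha,\ e_j+Ct_0^{-1}K^{1/2}h^{-\beta}\log^Cn\big\}.\]
After at most $J_1J_2$ iterations, this gives
\[\E|(u-\bar u)(t,x)|\lesssim t^{-1}J_1\big(J_2^{-\alpha/2}+J_1J_2n^{\kappa-\beta/4}\big)\log^Cn\lesssim n^{-\delta}t^{-1}.\]

\step3 Conclusion.\\
We take $x=y$ and sum over $D$. It remains to replace $\sum_x\bar P_t^{n\Omega}(x,x)$ by an integral. The boundary layer of width $t^{1/4}$ contributes $O(nt^{-3/4})$. Outside this layer, the gradient of the summand is $O(t^{-5/4})$. Both errors are $\lesssim n^{2-1/12}t^{-1}$.
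\end{proof}

\subsection{Cancellation of local terms}
Set
\[\mathcal F(n\Omega):=\log Z(n\Omega)+\tfrac12\log{\det}_\zeta(-\triangle_{n\Omega}),\qquad\mathbf v(\Omega):=(|\Omega|,|\partial\Omega|,N_+,N_-).\]
We recall from~\cite{BS} the expansion of the heat trace in a polygon with angles $\theta_i$,
\begin{equation}\label{eq:trace}
\Tr e^{t\triangle_\Omega}=\frac{|\Omega|}{4\pi t}-\frac{|\partial\Omega|}{8\sqrt{\pi t}}+\sum_i\frac{\pi^2-\theta_i^2}{24\pi\theta_i}+O(e^{-c/t}),\qquad t\downarrow0.
\end{equation}
The constant term is $\zeta_\Omega(0)=\frac{N_+}{16}-\frac{5N_-}{144}$. As in the Gaussian case~\cite{IK}, we compare domains that look alike locally.

\begin{lem}\label{lem:cancel}
Let $\Omega_j$ be finitely many polygons and let $a_j\in\R$ satisfy $\sum_ja_j\mathbf v(\Omega_j)=0$. Then $|\sum_ja_j\mathcal F(n\Omega_j)|\lesssim n^{-\beta}$.
\end{lem}

\begin{proof}
Call a grid vertex of \emph{type} $i\in\{1,2,3,4\}$ for $\Omega$ if it is adjacent to $i$ squares of $\Omega$, and let $M_i$ be the number of such vertices. We have
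\[N_+=M_1,\qquad N_-=M_3,\qquad|\partial\Omega|=M_1+M_2+M_3,\qquad4|\Omega|=\textstyle\sum_iiM_i.\]
The assumption therefore means that $\sum_ja_jM_i(\Omega_j)=0$ for each $i$. Choose a continuous $\chi\ge0$ supported in $[-\frac23,\frac23]^2$, invariant under the symmetries of the square, with $\sum_{z\in\Z^2}\chi(\cdot-z)=1$.

\step1 Comparison of two vertices of the same type.\\
Consider two such vertices, for polygons $\Omega$ and $\Omega'$. After a lattice isometry, both are at the origin and $D,D'$ coincide in $(-n,n)^2$. Drive the stationary solutions $\phi,\phi'$ by the same noise. In this square, $w:=\phi-\phi'$ solves~\eqref{eq:diff} on $D$ and vanishes outside $D$. Stationarity and~\eqref{eq:cacc} give, for $0<r<r'<1$ and $n$ large,
\begin{equation}\label{eq:w}
\E\sum_{|x|_\infty\le rn}\big(|\nabla w|^2+mw^2\big)\lesssim_{r,r'}n^{-2}\,\E\sum_{|x|_\infty\le r'n}w^2\lesssim\log n.
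\end{equation}
Iterating the first inequality and writing $\phi^2-\phi'^2=w(\phi+\phi')$, we get for all $l\ge1$,
\begin{equation}\label{eq:large}
\Big|\sum_x\chi(\tfrac xn)\,\E[\phi(x)^2-\phi'(x)^2]\Big|\lesssim_ln^3(mn^2)^{-l}.
\end{equation}

Let $S:=\{|x|_\infty\le\frac34n\}$. By~\eqref{eq:w}, we also have $\E\sum_S|\Aa-\Aa'|\lesssim n\log n$. Couple the two killed walks started at $x$ until they separate or approach the boundary of $S$. At a site $z$, they separate at a rate bounded by the sum of $|\Aa-\Aa'|$ over adjacent edges. Using $\sum_xP^D(s,z;0,x)\le1$ and~\eqref{eq:exit}, we obtain
\begin{equation}\label{eq:short}
\int_0^{n^{1/3}}\sum_x\chi(\tfrac xn)\,\E\big|(P^D-P^{D'})(t,x;0,x)\big|\,dt\lesssim n^{5/3}\log n.
\end{equation}

\step2 Integration in the mass.\\
Denoting by $\phi_j$ the field in $n\Omega_j$, set
\begin{gather*}
\Psi(m):=\sum_ja_j\,\E\|\phi_j\|_2^2,\qquad\bar\Psi(m):=\int_0^\infty e^{-mt}\,\Theta(t)\,dt,\\
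\Theta(t):=\sum_ja_j\Tr e^{t\bar a\triangle_{n\Omega_j}}.
\end{gather*}
We split each sum over sites with the partition of unity $\chi(\frac\cdot n-z)$. As the signed number of vertices of each type vanishes, $\Psi$ is a finite linear combination of the differences considered in Step~1. For the same reason, the signed numbers of sites and of edges vanish, so the corresponding combination of massive free energies tends to $0$ as $m\uparrow\infty$. Moreover, \eqref{eq:trace} gives $|\Theta(t)|\lesssim_l(t/n^2)^l$ for all $l$. Hence
\[\sum_ja_j\log Z(n\Omega_j)=\frac12\int_0^\infty\Psi,\qquad-\sum_ja_j\log{\det}_\zeta(-\triangle_{n\Omega_j})=\int_0^\infty\Theta(t)\frac{dt}t=\int_0^\infty\bar\Psi.\]

It remains to bound $\int_0^\infty|\Psi-\bar\Psi|$. The range $m\ge n^{\kappa-2}$ is negligible by~\eqref{eq:large} and the bound on $\Theta$. For $m\le n^{\kappa-2}$, we use~\eqref{eq:HS} and split the time integral. Times $t\le n^{1/3}$ contribute $O(n^{5/3}\log n)$ by~\eqref{eq:short}. Times $n^{1/3}\le t\le n^{2+\kappa}$ contribute $O(n^{2-\delta}\log n)$ by Lemma~\ref{lem:dir}. Larger times are negligible, as all traces are $\lesssim n^2e^{-ct/n^2}$. Thus $\int_0^\infty|\Psi-\bar\Psi|\lesssim n^{\kappa}(n^{-1/3}+n^{-\delta})\log n$, and we choose $\kappa$ small.
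\end{proof}

\subsection{Proof of Theorem~\ref{th:poly}}
Fix $\Omega$, set $f(n):=\mathcal F(n\Omega)$, and define $(Ef)(n):=f(2n)$. Since $\mathbf v(k\Omega)=(k^2|\Omega|,k|\partial\Omega|,N_+,N_-)$, Lemma~\ref{lem:cancel} applied to $\Omega,2\Omega,4\Omega,8\Omega$ gives
\[(E-1)(E-2)(E-4)f(n)=O(n^{-\beta}).\]
For $\mu\ge1$, the series $-\sum_{i\ge0}\mu^{-i-1}E^i$ inverts $E-\mu$ on sequences that are $O(n^{-\beta})$. For each $n$ there is therefore a polynomial $\wp_n$ of degree at most two such that
\[f(2^jn)=\wp_n(2^jn)+O\big((2^jn)^{-\beta}\big),\qquad\text{uniformly in $n\ge1$ and $j\ge0$}.\]
For fixed $n$, Lagrange interpolation at the nodes $1,2,4$ expresses $\mathbf v(n\Omega)$ in terms of $\mathbf v(\Omega),\mathbf v(2\Omega),\mathbf v(4\Omega)$. Applying Lemma~\ref{lem:cancel} to this relation at scale $2^j$, we find $f(2^jn)=\wp_1(2^jn)+o(1)$ as $j\uparrow\infty$. Hence $\wp_n=\wp_1$, that is,
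\[\mathcal F(n\Omega)=c_2(\Omega)n^2+c_1(\Omega)n+c_0(\Omega)+O(n^{-\beta}).\]
By Lemma~\ref{lem:cancel} again, each $c_i(\Omega)$ is a linear function of $\mathbf v(\Omega)$. As $c_i(k\Omega)=k^ic_i(\Omega)$ for all integers $k\ge1$, we deduce that $c_2(\Omega)$ is proportional to $|\Omega|$, that $c_1(\Omega)=-\sigma_\partial|\partial\Omega|$, and that $c_0(\Omega)=c_+N_++c_-N_-$, for constants independent of $\Omega$. Taking a square, and recalling that Dirichlet and periodic conditions give the same surface tension~\cite{FS,Sh}, we identify $c_2(\Omega)=-\sigma(0)|\Omega|$. Finally,
\[\log{\det}_\zeta(-\triangle_{n\Omega})=\log{\det}_\zeta(-\triangle_\Omega)-2\zeta_\Omega(0)\log n,\]
and the expansion follows from the value of $\zeta_\Omega(0)$ given by~\eqref{eq:trace}.\qed

\end{document}
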